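\documentclass[11pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\nsubsection}{\par\refstepcounter{equation}\medskip\noindent{\bf\theequation. }}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\rk}{\operatorname{rk}}
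\newcommand{\Char}{\operatorname{char}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}
\title[Essential dimension of generic hypersurfaces]{On the essential dimension of generic hypersurfaces over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of parameters needed to define the generic form and the generic hypersurface of degree $d$ in $n$ variables, over a field of any characteristic. In characteristic zero the bounds agree whenever $\gcd(n,d)$ has at most two prime factors, whatever the powers to which they divide $n$ and $d$. In particular, they agree for all $n$ when $d<30$. The main tool is a non-smooth unipotent subgroup of $\GL_{p^a}/\mu_p$ in characteristic $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A form of degree $d$ in $n$ variables has $N=\binom{n+d-1}{d}$ coefficients, and the hypersurfaces defined by such forms usually depend on $N-n^2$ moduli. However, a hypersurface need not have an equation over its field of moduli. The obstruction is a Brauer class of index dividing $n$ and exponent dividing $d$, and extra parameters are needed to split it. The total number of parameters required by the generic hypersurface $H_{n,d}$ is its essential dimension $\ed[H_{n,d}]$. There is a similar number $\ed[\phi_{n,d}]$ for the generic form; see Section~\ref{prel.ed}.

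Throughout, $S$ is the set of primes dividing $\gcd(n,d)$, and $n_p=p^{a_p}$ is the highest power of $p$ dividing $n$. Unless stated otherwise, we assume that
\begin{equation}\label{e.range}
n\ge 2,\qquad d\ge 3,\qquad (n,d)\ne(2,3),\ (2,4),\ (3,3).
\end{equation}

Over an algebraically closed field of characteristic zero, Berhuy and Reichstein \cite[Theorem 15.1]{br} proved that
\begin{equation}\label{e.br}
\ed[H_{n,d}]=N-n^2+\cd(\GL_n/\mu_d),
\end{equation}
where $\cd$ denotes canonical dimension. Using a theorem of Karpenko, they evaluated the right hand side when $\gcd(n,d)$ is a prime power \cite[Theorem 1.1]{br}. Reichstein and Vistoli \cite{rv} showed, again in characteristic zero, that no hypersurface needs more parameters than the generic one, and that forms need exactly one more. They also recorded the expected formula
\begin{equation}\label{e.expected}
\cd(\GL_n/\mu_d)=\sum_{p\in S}(n_p-1),
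\end{equation}
which comes from a conjecture of Colliot-Th\'el\`ene, Karpenko and Merkurjev \cite{ckm}. The only published case of \eqref{e.expected} with $|S|\ge2$ that we know of is $\prod_{p\in S}n_p=6$. It is settled in \cite{ckm} by means of the classification of rational surfaces.

Our main result allows two arbitrary prime powers, a further factor of $2$, and positive characteristic.

\begin{thm}\label{thm.main}
Let $k$ be a field and let $n,d$ satisfy \eqref{e.range}. Assume that either

\smallskip
(i) at most one prime $p\in S$ has $n_p>2$, or

\smallskip
(ii) exactly two primes $p,\ell\in S$ have $n_p,n_\ell>2$, and $\Char k\in\{0,p,\ell\}$.

\smallskip\noindent
Then
\[ \ed[H_{n,d}]=\binom{n+d-1}{d}-n^2+\sum_{q\in S}(n_q-1)
\]
and $\ed[\phi_{n,d}]=\ed[H_{n,d}]+1$.
\end{thm}

No condition is placed on the powers of $p$ and $\ell$ dividing $d$. This matters because, for fixed $d$, the exponent of the obstruction stays bounded while its index grows with $n$. A lower bound for $\cd(\PGL_n)$ would therefore not suffice. For example, if $n=2^a3^bm\ge2$ with $m$ prime to $6$, then in characteristic $0$, $2$ or $3$ the generic sextic has
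\[ \ed[H_{n,6}]=\binom{n+5}{6}-n^2+2^a+3^b-2 . \]

Theorem~\ref{thm.main} follows from an estimate valid for all $n$, $d$ and $k$. Call a subset $T\subset S$ \emph{admissible} if $|T|\le1$, or if $|T|=2$ and $\Char k$ is zero or belongs to $T$. Set
\[ b(T)=\sum_{p\in T}(n_p-1)+\sum_{p\in S\setminus T}a_p . \]

\begin{thm}\label{thm.bounds}
Let $k$ be a field, let $n,d$ satisfy \eqref{e.range}, and let $T\subset S$ be admissible. Then
\[ N-n^2+b(T)\ \le\ \ed[\phi_{n,d}]-1\ \le\ \ed[H_{n,d}]\ \le\ N-n^2+\sum_{p\in S}(n_p-1). \]
\end{thm}

To deduce Theorem~\ref{thm.main}, take $T=\{p\in S \mid n_p>2\}$ and note that $a_p=n_p-1$ when $n_p=2$. In characteristic zero this settles every pair with $d<30$ or $n<60$. We do not prove \eqref{e.expected} when three or more primes of $S$ have $n_p>2$; see Section~\ref{sect.remaining}.

The proof of the lower bound goes as follows. An economical equation for the generic form gives an equivariant family of rational self-maps of $\prod_{p\in S}\bbP^{n_p-1}$ with small images (Section~\ref{sect.forms}). We reduce this family modulo one prime $p$ and degenerate it to a single map, equivariant under a trigonalizable group (Sections~\ref{sect.families} and~\ref{sect.group}). The $p$-part of this group is not smooth, and it forces the map to be the identity on the factor $\bbP^{n_p-1}$. That factor splits off, and Karpenko's theorem can then be used at a second prime (Section~\ref{sect.lower}).

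Several ingredients have precedents. The degeneration is a version of the fixed point method of Reichstein--Youssin and Koll\'ar--Szab\'o \cite{ry}. Passing to leading terms of covariants is used by Kraft, L\"otscher and Schwarz \cite{kls}. Reduction modulo $p$ is applied to essential dimension in \cite{brv2}, \cite{fkw} and \cite{rs}, and non-smooth trigonalizable groups are studied from this point of view in \cite{tv}. The upper bound is the primary decomposition argument of \cite{br} and \cite{ckm}. The extra parameter for forms is modelled on \cite[Theorem 4.1]{brv1} and \cite{rv}.

\section{Notation and preliminaries}

Algebraic groups are affine group schemes of finite type, not necessarily smooth. A non-zero vector in a representation is \emph{semi-invariant} if it spans a subrepresentation. A group is \emph{unipotent} if each of its non-zero representations has a non-zero fixed vector. Such a group has no non-trivial characters. Groups of unitriangular matrices are unipotent, and so are $\alpha_p$ and extensions of unipotent groups; see \cite[Chapter 8]{wat}. We write $[w]$ for the point of a projective space defined by a vector $w \ne 0$, and $k([w])$ for the field generated by the ratios of the coordinates of $w$.

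\nsubsection {\bf Essential dimension.}\label{prel.ed}
Let $V_0$ be the space of forms of degree $d$ on $k^n$ and let $\phi=\phi_{n,d}$ be its generic point. Thus $k(\phi)=k(V_0)$ and $k([\phi])=k(\bbP(V_0))$. As in \cite[Section 14]{br}, we set
\begin{align*}
\ed[\phi_{n,d}]&=\min_{g\in\GL_n(k(\phi))}\trdeg_k k(\phi\circ g),\\
\ed[H_{n,d}]&=\min_{g\in\GL_n(k([\phi]))}\trdeg_k k([\phi\circ g]).
\end{align*}
The field $k(\phi\circ g)$ is generated over $k([\phi\circ g])$ by one element. Hence
\begin{equation}\label{e.plus1}
\ed[\phi_{n,d}]\le\ed[H_{n,d}]+1 .
\end{equation}
Neither number increases when $k$ is replaced by its algebraic closure.

\nsubsection {\bf Karpenko's theorem.}\label{prel.karpenko}
If $A$ is a central division algebra of prime power degree over any field, then every rational map from its Severi--Brauer variety $\SB(A)$ to itself is dominant. See \cite[Theorem 2.1]{kar1} or \cite[Theorem 4.3]{kar2}.

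\nsubsection {\bf Valuations.}
We will use the following standard form of Abhyankar's inequality.

\begin{lem}\label{lem.abh}
Let $E$ be a field with a valuation that is trivial on a subfield $F$. Suppose that the values of $f_1,\dots,f_a\in E^*$ are linearly independent over $\bbZ$. Suppose that $g_1,\dots,g_m$ lie in the valuation ring and have algebraically independent residues over $F$. Then $f_1,\dots,f_a,g_1,\dots,g_m$ are algebraically independent over $F$.
\end{lem}

\begin{proof}
Write a non-zero polynomial in these elements as $\sum_\beta Q_\beta(g)f^\beta$. If the polynomial $Q_\beta$ is non-zero, then $Q_\beta(g)$ has value $0$. So the terms that occur have distinct values, and their sum is not zero.
\end{proof}

\nsubsection {\bf Generic freeness.}

\begin{lem}\label{lem.free}
Assume \eqref{e.range}. Then some dense open subset of $\bbP(V_0)$ is a $\PGL_n$-torsor over a $k$-variety of dimension $N-n^2$.
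\end{lem}

\begin{proof}
It is enough to find a dense invariant open subset on which the stabilizer schemes are trivial. The quotient of such a subset is an algebraic space, and so contains a dense open subscheme.

Let $n\ge3$. By \cite[Th\'eor\`emes 1.6 and 1.7]{benoist}, the quotient by $\PGL_n$ of the space of smooth hypersurfaces is a separated Deligne--Mumford stack. Thus the stabilizers form a finite unramified group scheme over this space. By \cite[Theorem 1.6]{poonen}, some smooth hypersurface has no non-trivial linear automorphism. The stabilizer is then trivial in a neighbourhood of that point.

Let $n=2$, so that $d\ge5$. A set of $d$ distinct points of $\bbP^1$ has a finite reduced stabilizer, since a non-zero vector field has at most two zeros. If this stabilizer is non-trivial, it contains an element of prime order $\le d$. Such elements form finitely many conjugacy classes, each of dimension $2$. The $d$-point sets preserved by one of them depend on at most $d/2$ parameters. Since $2+d/2<d$, a general $d$-point set has trivial stabilizer.
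\end{proof}

\section{Families of rational maps}\label{sect.families}

In Sections~\ref{sect.families}--\ref{sect.lower} the field $k$ is algebraically closed. Here $S$ may be any finite set of primes, with integers $a_p\ge1$ and $n_p=p^{a_p}$. Set
\[ W_p=k^{n_p},\qquad G=\prod_{p\in S}\GL(W_p),\qquad P=\prod_{p\in S}\bbP(W_p). \]
Let $M_p$ be the space of polynomial maps $\bigoplus_{q\in S}W_q\to W_p$. The group $G$ acts on it by $(\gamma f)(x)=\gamma_p f(\gamma^{-1}x)$.

\begin{defn}
A \emph{system} over a field $F$ is a tuple $\Phi=(\Phi_p)_{p\in S}$, where each $\Phi_p$ is a non-zero polynomial map as above, has coefficients in $F$, and is homogeneous in each vector variable $x_q$. It defines a rational self-map of $P$ over $F$. The dimension of the image is the \emph{rank}
\[ \rk\Phi=\trdeg_F F([\Phi_p] \mid p\in S). \]
The empty system has rank $0$.
\end{defn}

\begin{lem}\label{lem.spec}
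Let $\cO$ be a valuation ring of $F$ with residue field $\kappa$, and let $\Phi$ be a system over $F$. Rescale each $\Phi_p$ so that its coefficients lie in $\cO$ and one of them is a unit. Then the reduction $\overline\Phi$ is a system over $\kappa$, and $\rk\overline\Phi\le\rk\Phi$.
\end{lem}

\begin{proof}
For each $p$, divide the coordinates of $\Phi_p$ by a coordinate with non-zero reduction. A non-trivial polynomial relation over $F$ among some of these ratios can be rescaled so that its coefficients lie in $\cO$ and one of them is a unit. It then reduces to a non-trivial relation over $\kappa$ among the corresponding ratios for $\overline\Phi$.
\end{proof}

\begin{defn}
A \emph{parameter space} is a finite-dimensional representation $V$ of $G$, defined over $\bbZ$, such that for every $p\in S$ the weights of the centre $\bbG_m\subset\GL(W_p)$ on $V$ are divisible by $p$. In other words, the central subgroups $\mu_p\subset\GL(W_p)$ act trivially. A \emph{family} over $k$ is a system $\Phi$ over $k(V)$, for some parameter space $V$, such that each $\Phi_p$ is a $G$-semi-invariant element of $k[V]\otimes M_p$.
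\end{defn}

\begin{lem}\label{lem.modp}
Suppose $\Char k=0$. Let $\Phi$ be a family over $k$ and let $p$ be a prime. Then there is a family of rank $\le\rk\Phi$ over an algebraically closed field of characteristic $p$.
\end{lem}

\begin{proof}
Extend the $p$-adic valuation to $k$. Let $\cO$ be the valuation ring and $\kappa$ its residue field, which is algebraically closed. Rescale each $\Phi_q$, as a polynomial in $(v,x)$, so that its coefficients lie in $\cO$ and one of them is a unit. Semi-invariance is an identity
\[ \Phi_q(\gamma v,\gamma x)=\chi_q(\gamma)\,\gamma_q\Phi_q(v,x), \]
where $\chi_q$ is a product of powers of determinants. Both sides have coefficients in $\cO$, so the identity persists over $\kappa$. Thus the reduction is a family over $\kappa$. To bound its rank, apply Lemma~\ref{lem.spec} to the Gauss valuation of $k(V)$, whose residue field is $\kappa(V)$.
\end{proof}

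\begin{lem}\label{lem.down}
Let $\Phi$ be a family with parameter space $V$. Let $\Gamma\to G$ be a homomorphism of algebraic groups such that $V$ has a complete $\Gamma$-stable flag. Then there is a system $\Psi$ over $k$ such that each $\Psi_p$ is $\Gamma$-semi-invariant and $\rk\Psi\le\rk\Phi$.
\end{lem}

\begin{proof}
Choose coordinates $t_1,\dots,t_m$ on $V$ such that, for every $k$-algebra $A$ and every $\gamma\in\Gamma(A)$,
\[ \gamma t_i\in\chi_i(\gamma)t_i+\sum_{j>i}At_j . \]
Here the $\chi_i$ are characters of $\Gamma$. Order monomials lexicographically, with $t_1>\dots>t_m$. Then $\gamma t^\alpha$ is the sum of $\chi^\alpha(\gamma)t^\alpha$ and smaller terms.

Let $t^{\alpha}$ be the largest monomial occurring in $\Phi_p$, and let $\Psi_p\in M_p$ be its coefficient. The coefficient of $t^\alpha$ in $\gamma\Phi_p$ is $\chi^\alpha(\gamma)\,\gamma\Psi_p$. Since $\Phi_p$ is semi-invariant, so is $\Psi_p$.

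The leading exponent defines a valuation on $k(V)$ with residue field $k$. For this valuation, $\Psi_p$ is the reduction of $t^{-\alpha}\Phi_p$. Lemma~\ref{lem.spec} now gives $\rk\Psi\le\rk\Phi$.
\end{proof}

\section{A trigonalizable group}\label{sect.group}

For each $p\in S$ we define a group $\Gamma_p$ acting on $W_p$ and containing the scalars $\mu_p$. Write $a=a_p$.

\nsubsection {\bf The case $p\ne\Char k$.}\label{ss.tame}
Index the basis $e_i$ of $W_p$ by $i\in I=(\bbZ/p\bbZ)^a$. Let $\langle\ ,\ \rangle$ be the standard pairing on $I$, and fix a primitive $p$th root of unity $\zeta$. Let $\Gamma_p$ be the finite Heisenberg group generated by the operators
\[ \sigma_j\colon e_i\mapsto e_{i+j},\qquad \delta_j\colon e_i\mapsto\zeta^{\langle i,j\rangle}e_i\qquad(j\in I). \]
Its commutator subgroup is $\mu_p$, and $\Gamma_p/\mu_p\simeq I\times I$.

\nsubsection {\bf The case $p=\Char k$.}\label{ss.wild}
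Identify $W_p$ with the algebra
\[ R=k[\xi_1,\dots,\xi_a]/(\xi_1^p,\dots,\xi_a^p), \]
and let $\fm$ be its maximal ideal. The group $U=1+\fm$ acts on $R$ by multiplication. It is unipotent, because it acts trivially on each quotient $\fm^i/\fm^{i+1}$.

For a $k$-algebra $A$, set
\[ \widetilde U(A)=\{u\in R\otimes A\mid u^p=1\}. \]
Every element of $\fm\otimes A$ has $p$th power zero. So $u^p=u_0^p$, where $u_0$ is the constant term of $u$, and therefore $\widetilde U=\mu_p\times U$.

The group $D=(\alpha_p)^a$ acts on $R$ by translations. That is, a point $t\in D(A)$ acts by the automorphism $\xi_i\mapsto\xi_i+t_i$ of the $A$-algebra $R\otimes A$. This is well defined because $t_i^p=0$. Algebra automorphisms preserve the equation $u^p=1$, so $D$ normalizes $\widetilde U$. Set
\[ \Gamma_p=\widetilde U\rtimes D . \]
The subgroup $\mu_p$ is central, and $\Gamma_p/\mu_p$ is an extension of $D$ by $\widetilde U/\mu_p\simeq U$. Hence $\Gamma_p/\mu_p$ is unipotent.

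\begin{defn}
Let $\Gamma_S=\prod_{p\in S}\Gamma_p$. A \emph{$\Gamma_S$-system} is a system over $k$ whose components are all $\Gamma_S$-semi-invariant.
\end{defn}

\begin{prop}\label{prop.down}
For every family $\Phi$ over $k$ there is a $\Gamma_S$-system of rank $\le\rk\Phi$.
\end{prop}

\begin{proof}
The group $\Gamma_S$ acts on the parameter space through $\prod_p\Gamma_p/\mu_p$. This is the product of a unipotent group and a finite abelian group. In any non-zero representation, the fixed vectors of the first factor form a non-zero subspace, and the second factor has a common eigenvector there. By induction on dimension, every finite-dimensional representation has a complete stable flag. Now apply Lemma~\ref{lem.down}.
\end{proof}

\section{A lower bound}\label{sect.lower}

We remove the primes of $S$ one at a time. When a prime $p$ has been singled out, we put $S'=S\setminus\{p\}$. We then write $x$ for the variable in $W_p$ and $y$ for the remaining variables.

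\begin{prop}\label{prop.wild}
Suppose $p=\Char k$ lies in $S$, and let $\Phi$ be a $\Gamma_S$-system. Then there is a $\Gamma_{S'}$-system $\Psi$ such that $\rk\Phi=n_p-1+\rk\Psi$.
\end{prop}

\begin{proof}
The groups $U$ and $D$ have no non-trivial characters, so they fix every component of $\Phi$. Let $m_q$ be the degree of $\Phi_q$ in $x$. Write the generic point of $R$ as $x=x_0u$, where $x_0$ is its constant term and $u$ is a point of $U$. Then
\begin{equation}\label{e.wild}
\Phi_p(x,y)=x_0^{m_p}\,u\cdot\Phi_p(1,y),\qquad
\Phi_q(x,y)=x_0^{m_q}\,\Phi_q(1,y)\quad(q\in S').
\end{equation}
In particular, the polynomials $c=\Phi_p(1,y)$ and $\Psi_q=\Phi_q(1,y)$ are non-zero. Since $\Gamma_{S'}$ acts trivially on $R$, the tuple $\Psi=(\Psi_q)_{q\in S'}$ is a $\Gamma_{S'}$-system.

The group $D$ fixes $1\in R$ and acts trivially on $y$. Hence it fixes the element $c=c(\xi)$ of $R\otimes k(y)$. Apply this to the tautological point $t$ of $D$ over
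\[ A=k(y)[t_1,\dots,t_a]/(t_1^p,\dots,t_a^p). \]
We get $c(\xi+t)=c(\xi)$ in $R\otimes A$. Setting $\xi=0$ gives $c(t)=c(0)$ in $A$. Thus $c$ is a non-zero scalar in $k(y)$.

By \eqref{e.wild}, we now have $[\Phi_p]=[x]$ and $[\Phi_q]=[\Psi_q]$ for $q\in S'$. So the rational map defined by $\Phi$ is the product of the identity of $\bbP(W_p)$ and the map defined by $\Psi$.
\end{proof}

\begin{prop}\label{prop.tame}
Suppose $p\in S$ and $p\ne\Char k$, and let $\Phi$ be a $\Gamma_S$-system. Then there is a $\Gamma_{S'}$-system $\Psi$ such that $\rk\Phi\ge a_p+\rk\Psi$.
\end{prop}

\begin{proof}
We use the notation of Section~\ref{ss.tame}. Write $x=\sum x_ie_i$ and $\Phi_p=\sum u_i(x,y)e_i$. Semi-invariance under the $\sigma_j$ shows that if one $u_i$ is zero, then all are. So every $u_i$ is non-zero.

Define $\omega\colon\bbZ^I\to I$ by $\omega(\alpha)=\sum_i\alpha_i\,i$. Let $\chi$ be the character of $\Phi_p$. If the monomial $x^\alpha$ occurs in $u_i$, then semi-invariance under $\delta_j$ gives
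\[ \zeta^{\langle i-\omega(\alpha),\,j\rangle}=\chi(\delta_j)\qquad\text{for all } j\in I. \]
Consequently, $\omega(\alpha)-i$ is independent of $i$ and $\alpha$.

Fix a lexicographic order on the monomials in $x$. The leading exponent extends to a homomorphism $\deg\colon k(x,y)^*\to\bbZ^I$, and $-\deg$ is a valuation with residue field $k(y)$. By the previous paragraph,
\[ \omega(\deg(u_i/u_0))=i . \]
Let $f_1,\dots,f_a$ be the ratios $u_i/u_0$, as $i$ ranges over a basis of $I$. Their values are linearly independent over $\bbZ$. Indeed, a relation with coprime coefficients would be mapped by $\omega$ to a non-trivial relation among the elements of this basis.

For $q\in S'$, let $\Psi_q(y)$ be the coefficient of the largest monomial in $x$ occurring in $\Phi_q$. Since $\Gamma_{S'}$ acts trivially on $x$, the tuple $\Psi$ is a $\Gamma_{S'}$-system. Every ratio of coordinates of $\Psi_q$ is the residue of the corresponding ratio for $\Phi_q$. So we can choose $\rk\Psi$ ratios of coordinates of the $\Phi_q$ whose residues are algebraically independent over $k$. By Lemma~\ref{lem.abh}, these ratios and $f_1,\dots,f_a$ are algebraically independent over $k$.
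\end{proof}

\begin{lem}\label{lem.last}
Suppose $S=\{\ell\}$ and $\ell\ne\Char k$. Then every $\Gamma_S$-system has rank $n_\ell-1$.
\end{lem}

\begin{proof}
Such a system defines a rational self-map $f$ of $\bbP(W_\ell)$, equivariant for $\Gamma_\ell/\mu_\ell\simeq(\bbZ/\ell\bbZ)^{2a}$, where $a=a_\ell$. Let $K=k(s_1,t_1,\dots,s_a,t_a)$ be a rational function field. Adjoining $\ell$th roots of the $2a$ variables gives a torsor under this group over $K$. The twist of $\End(W_\ell)$ by this torsor is the tensor product of symbol algebras
\[ A=(s_1,t_1)_\ell\otimes\dots\otimes(s_a,t_a)_\ell . \]
This is a division algebra, since it is a central localization of a twisted Laurent polynomial ring and so has no zero divisors. The twist of $f$ is a rational self-map of $\SB(A)$. By Karpenko's theorem (Section~\ref{prel.karpenko}) it is dominant, and hence so is $f$.
\end{proof}

\begin{thm}\label{thm.family}
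If $T\subset S$ is admissible, then every family over $k$ has rank at least $b(T)$.
\end{thm}

\begin{proof}
If $\Char k=0$ and $|T|=2$, we use Lemma~\ref{lem.modp} to pass to a field whose characteristic lies in $T$. If $\Char k\in S\setminus T$, then $|T|\le1$ and we add $\Char k$ to $T$. This does not decrease $b(T)$, since $n_p-1\ge a_p$. We may thus assume that $\Char k\notin S\setminus T$, and that $T$ contains at most one prime different from $\Char k$.

By Proposition~\ref{prop.down}, it suffices to bound the rank of a $\Gamma_S$-system. If $\Char k=p\in T$, Proposition~\ref{prop.wild} removes $p$ and contributes $n_p-1$. Proposition~\ref{prop.tame} then removes the primes $q\in S\setminus T$ one by one, each contributing $a_q$. At most one prime $\ell\in T$ remains, and by Lemma~\ref{lem.last} it contributes $n_\ell-1$.
\end{proof}

\section{Essential dimensions of forms and hypersurfaces}\label{sect.forms}

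We return to the set $S$ and the integers $n_p$ determined by $n$ and $d$.

\begin{prop}\label{prop.family}
Suppose $k$ is algebraically closed and $\ed[\phi_{n,d}]=N-n^2+c+1$. Then there is a family over $k$ of rank $\le c$.
\end{prop}

\begin{proof}
Write $k^n=W=W_0\otimes\bigotimes_{p\in S}W_p$, with $G$ acting trivially on $W_0$. Let $e_1,\dots,e_n$ be the standard basis of $W$, and fix $0\ne w_0\in W_0$. For each $p\in S$, choose a positive integer $r_p$ which is congruent to $1$ modulo $p$ and divisible by the other primes of $S$. Set
\[ V=V_0\oplus\End(W)^n\oplus\bigoplus_{p\in S}\Hom(W^{\otimes r_p},W_p). \]
The centre of $\GL(W_q)$ acts with weight $-d$ on $V_0$ and with weight $0$ on $\End(W)$. On $\Hom(W^{\otimes r_p},W_p)$ it acts with weight $1-r_p$ if $p=q$, and with weight $-r_p$ otherwise. All these weights are divisible by $q$, so $V$ is a parameter space.

Let $(\phi,(\alpha_i),(\beta_p),(x_p))$ be the generic point of $V\times\prod_pW_p$. Put $\Omega=k(\phi,\alpha,x)$ and define a matrix $h$ over $\Omega$ by
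\[ he_i=\alpha_i\Bigl(w_0\otimes\bigotimes_{p\in S}x_p\Bigr),\qquad i=1,\dots,n. \]
The entries of $h$ are algebraically independent over $k(\phi)$. In particular, $h$ is invertible.

Choose a rational map $g\colon V_0\dashrightarrow\GL(W)$ such that $k(\phi\circ g(\phi))$ has transcendence degree $N-n^2+c+1$. Let $\lambda$ be a new variable. The form $\psi=\lambda^d\,\phi\circ h$ is a generic point of $V_0$, so we may set
\[ \theta=\lambda h\cdot g(\psi)\in\GL_n(\Omega(\lambda)). \]
Then $\phi\circ\theta=\psi\circ g(\psi)$ and $k(\phi,\theta)=k(\phi\circ\theta,\theta)$. This field therefore has transcendence degree at most $(N-n^2+c+1)+n^2$ over $k$. That is,
\begin{equation}\label{e.theta}
\trdeg_{k(\phi)}k(\phi,\theta)\le c+1 .
\end{equation}

The coordinates of $\theta e_1$ lie in $\lambda\cdot\Omega(\lambda^d)$. Expanding in powers of $\lambda$, we get
\[ \theta e_1=\lambda^m w+\text{higher order terms},\qquad 0\ne w\in W\otimes\Omega, \]
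with $m\equiv1\pmod d$. In particular, $m\ne0$. So the $\lambda$-adic valuation is non-trivial on $k(\phi,\theta)$ and trivial on $k(\phi)$, and its residue field on $k(\phi,\theta)$ contains $k(\phi,[w])$. Lemma~\ref{lem.abh} and \eqref{e.theta} give
\begin{equation}\label{e.w}
\trdeg_{k(\phi)}k(\phi,[w])\le c .
\end{equation}

An element $\gamma\in G(k)$ replaces $\phi$ by $\phi\circ\gamma^{-1}$ and $h$ by $\gamma h$. It leaves $\psi$ unchanged, and so replaces $w$ by $\gamma w$. Rescaling one of the $x_p$ has the same effect on $\theta$ as rescaling $\lambda$, and so does not change $[w]$. Moreover, $\beta_p(w^{\otimes r_p})\ne0$, because $\beta_p$ is generic over $\Omega$. Therefore
\[ f_p=[\beta_p(w^{\otimes r_p})]\qquad(p\in S) \]
defines a $G(k)$-equivariant rational map $V\times P\dashrightarrow P$. The points $f_p$ are defined over $k(V)([w])$. By \eqref{e.w}, this field has transcendence degree $\le c$ over $k(V)$.

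Represent $f_p$ by a polynomial map $\Phi_p\in k[V]\otimes M_p$ whose coordinates have no common factor. Such a representative is unique up to $k^*$. Hence it is homogeneous in each $x_q$, and its span is $G(k)$-stable. Since $G$ is smooth and $k$ is algebraically closed, $\Phi_p$ is $G$-semi-invariant. Thus $(\Phi_p)$ is a family of rank $\le c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.bounds}]
For the first inequality we may assume that $k$ is algebraically closed. It then follows from Proposition~\ref{prop.family} and Theorem~\ref{thm.family}. The second inequality is \eqref{e.plus1}.

For the third, let $\tau$ be the generic fibre of the torsor in Lemma~\ref{lem.free}. It is a $\PGL_n$-torsor over a field $K$ of transcendence degree $N-n^2$, and its function field is $L=k([\phi])$. Let $A$ be the corresponding central simple $K$-algebra of degree $n$. The universal hypersurface descends to a divisor of degree $d$ on the Severi--Brauer variety obtained by twisting $\bbP^{n-1}$ by $\tau$. Hence the exponent of $A$ divides $d$; see \cite[(5.2)]{artin}. It follows that $A$ is Brauer equivalent to $\bigotimes_{p\in S}A_p$, where $A_p$ is a division algebra of degree dividing $n_p$.

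Since $L$ splits $A$, the variety $\prod_{p\in S}\SB(A_p)$ has an $L$-point. The residue field $E$ of its image satisfies
\[ K\subset E\subset L,\qquad\trdeg_KE\le\sum_{p\in S}(n_p-1), \]
and $E$ splits $A$. Thus $\tau$ has an $E$-point. Over $L$, this point and the generic point $[\phi]$ of $\tau$ differ by an element of $\PGL_n(L)$, which lifts to $\GL_n(L)$. In other words, $k([\phi\circ g])\subset E$ for some $g\in\GL_n(L)$. We conclude that $\ed[H_{n,d}]\le\trdeg_kE$, as required.
\end{proof}

Let $\operatorname{Forms}_{n,d}$ and $\operatorname{Hypersurf}_{n,d}$ be the functors of all forms and all hypersurfaces of degree $d$ in $n$ variables, up to linear change of coordinates.

\begin{cor}\label{cor.cd}
Suppose $\Char k=0$, $n\ge2$ and $d\ge1$.

\smallskip
(a) For every $T\subset S$ with $|T|\le2$,
\[ b(T)\le\cd(\GL_n/\mu_d)\le\sum_{p\in S}(n_p-1). \]

(b) If at most two primes $p\in S$ have $n_p>2$, then \eqref{e.expected} holds. If \eqref{e.range} holds as well, then
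\[ \ed_k\operatorname{Hypersurf}_{n,d}=\ed_k\operatorname{Forms}_{n,d}-1=N-n^2+\sum_{p\in S}(n_p-1). \]
\end{cor}

\begin{proof}
(a) The upper bound follows from primary decomposition; see \cite[(2)]{ckm}. The canonical dimension of a group does not increase under extension of the base field, so for the lower bound we may assume that $k$ is algebraically closed. By \cite[Lemma 11.2]{br}, $\cd(\GL_n/\mu_d)$ depends only on $n$ and $\gcd(n,d)$. After replacing $d$ by $d+5n$, we may thus assume \eqref{e.range}. Now combine \eqref{e.br} with Theorem~\ref{thm.bounds}.

(b) The first assertion follows from (a). The second follows from the first and \cite[Theorem 1.1]{rv}, which states that
\[ \ed_k\operatorname{Hypersurf}_{n,d}=\ed_k\operatorname{Forms}_{n,d}-1=N-n^2+\cd(\GL_n/\mu_d) \]
whenever $\Char k=0$ and \eqref{e.range} holds.
\end{proof}

\section{The remaining cases}\label{sect.remaining}

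In characteristic zero, Theorem~\ref{thm.main} leaves open exactly those pairs $(n,d)$ for which at least three primes of $S$ have $n_p>2$. The bounds of Theorem~\ref{thm.bounds} then differ by $\sum_{p\in S\setminus T}(n_p-1-a_p)$.

\begin{example}
The smallest such pair is $(n,d)=(60,30)$. Taking $T=\{2,5\}$, we find that $\ed[H_{60,30}]-N+60^2$ is $8$ or $9$. Formula \eqref{e.expected} predicts $9$.
\end{example}

\begin{remark}
The restriction to two large prime powers arises because Proposition~\ref{prop.wild} applies only to the characteristic, and Karpenko's theorem is used at only one other prime. The proof gives the following sufficient condition for further cases. Suppose that, for some $p\in S$, every $\Gamma_{S\setminus\{p\}}$-system over an algebraically closed field of characteristic $p$ defines a dominant map. Then the conclusion of Theorem~\ref{thm.main} holds in characteristics $0$ and $p$. This condition concerns only rational self-maps of a product of projective spaces that commute with a finite abelian group. We do not know whether it always holds.
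\end{remark}

\begin{thebibliography}{99}

\bibitem{artin} M. Artin, \emph{Brauer--Severi varieties}, in: Brauer groups in ring theory and algebraic geometry, Lecture Notes in Math. 917, Springer, 1982, 194--210.

\bibitem{benoist} O. Benoist, \emph{S\'eparation et propri\'et\'e de Deligne--Mumford des champs de modules d'intersections compl\`etes lisses}, J. London Math. Soc. (2) 87 (2013), 138--156; arXiv:1111.1582.

\bibitem{br} G. Berhuy and Z. Reichstein, \emph{On the notion of canonical dimension for algebraic groups}, Adv. Math. 198 (2005), 128--171; arXiv:math/0404391.

\bibitem{brv1} P. Brosnan, Z. Reichstein and A. Vistoli, \emph{Essential dimension of moduli of curves and other algebraic stacks}, J. Eur. Math. Soc. 13 (2011), 1079--1112.

\bibitem{brv2} P. Brosnan, Z. Reichstein and A. Vistoli, \emph{Essential dimension in mixed characteristic}, Doc. Math. 23 (2018), 1587--1600.

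\bibitem{ckm} J.-L. Colliot-Th\'el\`ene, N. A. Karpenko and A. S. Merkurjev, \emph{Rational surfaces and the canonical dimension of $\PGL_6$}, St. Petersburg Math. J. 19 (2008), 793--804; arXiv:math/0611777.

\bibitem{fkw} B. Farb, M. Kisin and J. Wolfson, \emph{The essential dimension of congruence covers}, Compos. Math. 157 (2021), 2407--2432.

\bibitem{kar1} N. A. Karpenko, \emph{On anisotropy of orthogonal involutions}, J. Ramanujan Math. Soc. 15 (2000), 1--22.

\bibitem{kar2} N. A. Karpenko, \emph{Upper motives of algebraic groups and incompressibility of Severi--Brauer varieties}, J. Reine Angew. Math. 677 (2013), 179--198.

\bibitem{kls} H. Kraft, R. L\"otscher and G. W. Schwarz, \emph{Compression of finite group actions and covariant dimension, II}, J. Algebra 322 (2009), 94--107.

\bibitem{poonen} B. Poonen, \emph{Varieties without extra automorphisms III: hypersurfaces}, Finite Fields Appl. 11 (2005), 230--268.

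\bibitem{rs} Z. Reichstein and F. Scavia, \emph{The behavior of essential dimension under specialization}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022); arXiv:2112.12840.

\bibitem{rv} Z. Reichstein and A. Vistoli, \emph{A genericity theorem for algebraic stacks and essential dimension of hypersurfaces}, arXiv:1103.1611.

\bibitem{ry} Z. Reichstein and B. Youssin, \emph{Essential dimensions of algebraic groups and a resolution theorem for $G$-varieties}, with an appendix by J. Koll\'ar and E. Szab\'o, Canad. J. Math. 52 (2000), 1018--1056.

\bibitem{tv} D. Tossici and A. Vistoli, \emph{On the essential dimension of infinitesimal group schemes}, Amer. J. Math. 135 (2013), 103--114.

\bibitem{wat} W. C. Waterhouse, \emph{Introduction to affine group schemes}, Graduate Texts in Math. 66, Springer, 1979.

\end{thebibliography}

\end{document}
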